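\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\Big\lVert#1\Big\rVert}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Coarse copies of $L_p$]{Coarse Copies of $L_p$ in Subspaces of $L_q$:\\ Linear Rigidity and Its Threshold}
\author{Claude}
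\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $2<p<\infty$. We show that a closed subspace of $L_p$ which contains $L_p$ coarsely, uniformly or quasisymmetrically already contains it linearly. More generally, if $p\le q<\infty$ and
$$\frac p4+\frac1q>1,$$
then $L_p$ embeds in one of these senses into a closed subspace $Y$ of $L_q$ if and only if $Y$ contains an isomorphic copy of $L_q$. The threshold is sharp: whenever $p/4+1/q<1$, we construct a coarse embedding of $L_p$ into a subspace of $L_q$ which contains no copy of $L_q$. As an application, the complemented subspaces of $L_p$ contain an uncountable chain which is strictly increasing for coarse embeddability.
\end{abstract}

\maketitle

\section{Introduction}

Sar\i\ \cite{Sari} recently found a coarse Lipschitz embedding of $c_0$ into a separable dual space. The target is an $\ell_1$-sum of spaces isomorphic to $\ell_1$. Thus a space can be coarsely universal and still be small from the linear point of view. We ask whether this can happen inside the Lebesgue spaces: which subspaces of $L_q=L_q[0,1]$ contain $L_p$ coarsely?

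For $1\le p\le2$, the space $L_p$ coarsely embeds into every $\ell_q$ \cite{Nowak}. For $p>2$, Mendel and Naor \cite{MN04,MN08} showed that $L_p$ embeds coarsely or uniformly into $L_q$ exactly when $q\ge p$. Naor \cite{NaorQS} proved the same for quasisymmetric embeddings. The invariant behind these results, metric cotype, involves only finite subsets. Every non-Hilbertian subspace of $L_q$, $q>2$, contains $\ell_q$ \cite{KP}, and hence contains all finite subsets of $L_q$ with bounded distortion. So no invariant of this kind can answer our question. Its smallest instance, whether $L_p$ coarsely embeds into $\ell_p$, is Problem~24 in the book of Baudier and Lancien \cite{BL}. The closest earlier results concern this instance. Kalton and Randrianarivony \cite{KR} excluded coarse Lipschitz embeddings, Baudier \cite{Baudier} bounded the compression exponent, and \'Swi\k{e}cicki \cite{Sw} excluded equivariant coarse embeddings.

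We treat all subspaces at once. For $2<p<\infty$ and every closed subspace $Y$ of $L_p$, we prove that
\[
L_p\text{ coarsely embeds into }Y
\quad\Longleftrightarrow\quad
L_p\text{ is isomorphic to a subspace of }Y .
\]
No assumption is made on the moduli of the embedding, and the same holds for uniform and for quasisymmetric embeddings. This is the case $q=p$ of Theorem~\ref{thm:main}. That theorem produces a linear copy of $L_q$ in any subspace of $L_q$ containing $L_p$ in one of these senses, provided that $p/4+1/q>1$. The condition holds when $q=p$, and for every $q$ when $p\ge4$. One consequence is that the complemented subspaces of $L_p$ fall into uncountably many classes under mutual coarse embeddability; see Corollary~\ref{cor:chain}.

On the other side of the threshold the conclusion is false. Theorem~\ref{thm:flexible} shows that, for $p>2$ and $p/4+1/q<1$, the space $L_p$ coarsely embeds into a subspace of $L_q$ with no copy of $L_q$. For example, a coarse copy of $L_3$ forces a linear copy of $L_q$ when $3\le q<4$, and does not when $q>4$. We do not settle the boundary case $p/4+1/q=1$.

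To prove rigidity, we evaluate an embedding on a sum of $k$ random dyadic sign functions. The influences of the signs lying over a dyadic interval $I$ have a weak limit $\nu(I)\in L_{q/2}$. If the functions $\nu(I)$ retain some disjointness at all scales, then $Y$ contains $L_q$. If they do not, then resampling all signs over a random set of measure $k^{-2+2/q}$ moves the image by a bounded amount. In $L_p$ this resampling has length about $k^{1/2-(2-2/q)/p}$, which is unbounded precisely when $p/4+1/q>1$. To construct the embedding, we cut a function into martingale blocks according to the size of its tails, and encode separately the two terms in the Burkholder--Rosenthal inequality.

Several ingredients have earlier sources. Limits of square functions are used to find copies of $L_q$ in \cite[Section~9]{JMST}, and limiting conditional variances are central in \cite{HOS}. Lemma~\ref{lem:rare} plays the role of the concentration theorem of \cite{KR}. The comparison of two noises in Lemma~\ref{lem:rows} is in the spirit of \cite{NSpyth}, and its random sampling step follows the pattern of the metric $X_p$ inequalities \cite{NSxp,NaorRiesz}. Our embedding uses tent functions as in \cite{AB}, and the coupling by exponential clocks (see \cite{AS}). It ends, as does the construction in \cite{Sari}, with an annular decomposition in the manner of Kalton \cite{Kalton}.

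\section{Preliminaries}

All spaces are real, and subspaces are closed. We write $\D_l$ for the dyadic intervals of length $2^{-l}$ in $[0,1)$, and $\D=\bigcup_l\D_l$.

\subsection{Nonlinear embeddings}
For a map $f$ between Banach spaces put
$$
\omega_f(t)=\sup_{\norm{x-y}\le t}\norm{f(x)-f(y)},\qquad
\rho_f(t)=\inf_{\norm{x-y}\ge t}\norm{f(x)-f(y)}.
$$
Then $\omega_f(st)\le(1+s)\omega_f(t)$. The map is a \emph{coarse embedding} if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\omega_f(0+)=0$ and $\rho_f(t)>0$ for $t>0$. It is a \emph{quasisymmetric embedding} if it is injective and, for some homeomorphism $\eta$ of $[0,\infty)$,
$$
\norm{f(x)-f(y)}\le\eta\Big(\frac{\norm{x-y}}{\norm{x-z}}\Big)\norm{f(x)-f(z)}\qquad(x\ne z).
$$
As the domain is connected, we may take $\eta(t)=C\max\{t^b,t^{1/b}\}$ \cite[Chapter~11]{Heinonen}. Quasisymmetric embeddings are uniformly continuous on bounded sets. For coarse embeddings we obtain continuity by a Chebyshev center argument.

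\begin{lemma}\label{lem:smooth}
Let $Y\subseteq L_q$, $2\le q<\infty$, and let $g:X\to Y$ have $\omega_g$ finite. Then $g$ is at bounded distance from a uniformly continuous map $f:X\to Y$.
\end{lemma}

\begin{proof}
Put $b=\omega_g(3)$, and let $f(x)$ minimize over $Y$ the continuous, convex and coercive function
$$\Theta_x(y)=\int_1^2\sup_{\norm{z-x}\le t}\norm{g(z)-y}^q\,dt .$$
Since $\norm{g(x)-f(x)}^q\le\Theta_x(f(x))\le\Theta_x(g(x))$, we have $\norm{g(x)-f(x)}\le b$. Let $h=\norm{x-x'}\le1$. Shifting $t$ by $h$ shows that $|\Theta_x-\Theta_{x'}|\le(3b)^qh$ at both $f(x)$ and $f(x')$. Hence $\Theta_x(f(x'))\le\Theta_x(f(x))+2(3b)^qh$. Clarkson's inequality now gives
$$
\Theta_x(f(x))\le\Theta_x\Big(\frac{f(x)+f(x')}2\Big)\le\Theta_x(f(x))+(3b)^qh-2^{-q}\norm{f(x)-f(x')}^q .
$$
Thus $\norm{f(x)-f(x')}\le6bh^{1/q}$.
\end{proof}

\subsection{Martingale inequalities}
Let $2\le q<\infty$. For martingale differences $(d_n)$, the Burkholder and Burkholder--Rosenthal inequalities \cite{Burkholder} state that
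\begin{equation}\label{eq:BR}
\Norm{\sum d_n}_q\approx\Norm{\Big(\sum d_n^2\Big)^{1/2}}_q
\approx\Norm{\Big(\sum \E_{n-1}d_n^2\Big)^{1/2}}_q+\Big(\sum\norm{d_n}_q^q\Big)^{1/q}.
\end{equation}
For conditional expectations $\E_n$ on nested $\sigma$-algebras and arbitrary functions $g_n$, the dual form of Doob's inequality gives
\begin{equation}\label{eq:doob}
\Norm{\Big(\sum\E_ng_n^2\Big)^{1/2}}_q\lesssim\Norm{\Big(\sum g_n^2\Big)^{1/2}}_q .
\end{equation}
For a stationary reversible Markov chain $(Z_n)$ on a finite set and a real function $H$, we have \cite[Section~4]{NPSS}
\begin{equation}\label{eq:markov}
\norm{H(Z_n)-H(Z_0)}_q\lesssim\sqrt n\,\norm{H(Z_1)-H(Z_0)}_q .
\end{equation}
The constants in these inequalities depend only on $q$.

\subsection{Noise}
On a product probability space, $T_s$ denotes the Markov operator which resamples each coordinate independently with probability $1-e^{-s}$. On a cube $\{-1,1\}^\Lambda$ it multiplies the Walsh function $\xi_W=\prod_{i\in W}\xi_i$ by $e^{-s|W|}$.

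\section{A square function criterion for containing $L_q$}

Fix $2<q<\infty$, put $r=q/2$, and let $Y\subseteq L_q$. For a subspace $Y_0$ of $Y$, let $\mathcal S(Y_0)$ be the closure in $L_r$ of the set of finite sums $\sum u_i^2$ with $u_i\in Y_0$. Put
$$\V(Y)=\bigcap\{\mathcal S(Y_0):Y_0\text{ has finite codimension in }Y\}.$$
These sets are closed convex cones.

\begin{lemma}\label{lem:realize}
Let $0\ne v\in\V(Y)$, let $\G$ be a finite algebra of measurable subsets of $[0,1]$, and let $\eps>0$. There is $y\in Y$ with
$$\E(y|\G)=0,\qquad\norm{\E(y^2-v|\G)}_r\le2\eps,\qquad\norm y_q\le C_q\norm v_r^{1/2}.$$
\end{lemma}

\begin{proof}
We may assume $\eps\le\norm v_r$. For $i=1,2,\ldots$ choose successively finite families $(u_{i,s})_s$ in $Y$ such that
$$
\Norm{\sum_su_{i,s}^2-v}_r\le\eps,\qquad \E(u_{i,s}|\G)=0,\qquad \E(u_{i,s}u_{i',s'}|\G)=0\quad(i'<i).
$$
This is possible because the last two requirements define a subspace of finite codimension. With independent random signs put $z_i=\sum_s\pm u_{i,s}$ and $y=n^{-1/2}\sum_{i\le n}z_i$. Then $\E(y^2|\G)=n^{-1}\sum_{i\le n}\E(z_i^2|\G)$. The summands are independent random vectors in a fixed finite-dimensional space. Their means are within $\eps$ of $\E(v|\G)$, and their second moments are bounded by the Khintchine--Kahane inequalities. So the second conclusion holds with probability tending to one as $n\to\infty$. By Khintchine's inequality, the third holds with probability at least $1/2$.
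\end{proof}

A map $\nu$ on $\D$ is \emph{additive} if its value at each interval is the sum of its values at the two halves.

\begin{proposition}\label{prop:linear}
Suppose that $Y$ contains no isomorphic copy of $L_q$. If $\nu:\D\to\V(Y)$ is additive and $\max_{I\in\D_l}\norm{\nu(I)}_r\to0$, then
$$\lim_{l\to\infty}\sum_{I\in\D_l}\norm{\nu(I)}_r^r=0.$$
\end{proposition}

\begin{proof}
Identify $\D$ with the cylinders of the Cantor set $\Delta$, and put
$$
\lambda(I)=\int\nu(\Delta)^{r-1}\nu(I),\qquad
\mu(I)=\lim_l\sum_{J\in\D_l,\,J\subseteq I}\norm{\nu(J)}_r^r .
$$
The sums decrease with $l$, since $\nu\ge0$. Both $\lambda$ and $\mu$ extend to Borel measures on $\Delta$. We have $\mu\le\lambda$, and $\lambda$ is nonatomic by H\"older's inequality. We must show that $\mu=0$.

For $h=\sum_{I\in\D_l}c_I\one_I$ put $Nh=\sum c_I\nu(I)$. Pointwise, $|Nh|^r\le\nu(\Delta)^{r-1}\sum|c_I|^r\nu(I)$, and $(Nh)^r\ge\sum c_I^r\nu(I)^r$ if $h\ge0$. Thus $N$ extends to $L_r(\lambda)$, and for every $h\ge0$ in that space,
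$$Nh\in\V(Y),\qquad\norm h_{L_r(\mu)}\le\norm{Nh}_r\le\norm h_{L_r(\lambda)}.$$
Suppose $\mu\ne0$. Choose $S$ with $\lambda(S)>0$ on which $d\mu/d\lambda$ is bounded away from zero. Halve $S$ repeatedly to obtain sets $S_I$, $I\in\D$, with $\lambda(S_I)=|I|\lambda(S)$. Enumerate $\D$ as $(I_n)_{n\ge1}$, and put $v_n=N\one_{S_{I_n}}\in\V(Y)$. For finitely supported scalars $c=(c_n)$,
\begin{equation}\label{eq:profiles}
\Norm{\sum c_n^2v_n}_r^{1/2}\approx\sigma(c):=\Norm{\Big(\sum c_n^2\one_{I_n}\Big)^{1/2}}_q,
\qquad\sum|c_n|^q|I_n|\le\sigma(c)^q .
\end{equation}

Let $\eps_n=\eps2^{-n}|I_n|^{1/q}$. We choose finite algebras $\G_0\subseteq\G_1\subseteq\cdots$ and $y_n\in Y$ so that $d_n=\E(y_n|\G_n)$ satisfies
$$
\E(d_n|\G_{n-1})=0,\quad\norm{y_n-d_n}_q\le\eps_n,\quad
\norm{\E(d_n^2|\G_{n-1})-v_n}_r\le\eps_n^2,\quad\norm{d_n}_q\lesssim|I_n|^{1/q}.
$$
Indeed, suppose $\G_{n-1}$ is so fine that $\norm{v_n-\E(v_n|\G_{n-1})}_r\le\eps_n^2/3$. Take $y_n$ from Lemma~\ref{lem:realize}. Then take $\G_n$ fine enough to approximate both $y_n$ and $v_{n+1}$.

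Replacing $y_n$ by $d_n$, and $\E(d_n^2|\G_{n-1})$ by $v_n$, causes errors of at most $\eps\sigma(c)$ in the terms of \eqref{eq:BR}. For small $\eps$, \eqref{eq:BR} and \eqref{eq:profiles} therefore give $\norm{\sum c_ny_n}_q\approx\sigma(c)$. So $(y_n)$ is equivalent to the Haar system without its constant function. Its closed span is isomorphic to $L_q$, a contradiction.
\end{proof}

\section{Inequalities on product spaces}

In this section $2<q<\infty$, and implicit constants depend only on $q$.

\begin{lemma}\label{lem:rare}
Let $\phi\in L_q$ be a function of independent random variables $\zeta_1,\ldots,\zeta_k$. Let $\E^j$ denote integration in $\zeta_j$ alone, and put $\partial_j=1-\E^j$. Then
$$\norm\phi_q^q\le2^q\sum_{j=1}^k\norm{\partial_j\phi}_q^q+C_{q,k}\norm\phi_2^q .$$
\end{lemma}

\begin{proof}
Put $\eps=2^{-q}/k$, $\lambda=\eps^{-(k+1)/2}$ and $A=\{|\phi|>\lambda\norm\phi_2\}$. Let $P_j=\PP(A\,|\,\zeta_1,\ldots,\zeta_j)$. Since $P_0\le\eps^{k+1}$ and $P_k=1$ on $A$, the set $A$ is covered by the events
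$$A_j=\{P_{j-1}\le\eps^{k+2-j},\ P_j>\eps^{k+1-j}\},\qquad1\le j\le k .$$
The event $A_j$ does not involve the variables after $\zeta_j$, so Markov's inequality gives $\E^j\one_{A_j}\le\eps$. Hence $\norm{\one_{A_j}\E^j\phi}_q^q\le\eps\norm\phi_q^q$. Writing $\phi=\partial_j\phi+\E^j\phi$ on $A_j$, we obtain
$$\norm\phi_q^q\le\lambda^q\norm\phi_2^q+2^{q-1}\sum_j\norm{\partial_j\phi}_q^q+2^{q-1}k\eps\norm\phi_q^q .$$
The last term is $\frac12\norm\phi_q^q$.
\end{proof}

Now let a finite set $\Lambda$ be partitioned into \emph{rows} $\Lambda_I$. For a real function $H$ on $\{-1,1\}^\Lambda$ and a set $B$ of rows, let $E_BH$ be the average of $H$ over the coordinates in those rows. Put
$$
D_I=1-E_{\{I\}},\qquad\nabla H=\Big(\sum_I|D_IH|^2\Big)^{1/2},\qquad J(H)=\Big(\sum_I\norm{D_IH}_q^q\Big)^{1/q}.
$$

\begin{lemma}\label{lem:rows}
For $s>0$,
\begin{equation}\label{eq:smoothing}
J(T_sH)\lesssim s^{-1/q}\norm H_q,\qquad\norm{\nabla T_sH}_q\lesssim s^{-1/2}\norm H_q .
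\end{equation}
If $B$ contains each row independently with probability $\vartheta$, then
\begin{equation}\label{eq:sampling}
\big(\E\norm{H-E_BH}_q^q\big)^{1/q}\lesssim\vartheta^{1/2}\norm{\nabla H}_q+\vartheta^{1/q}J(H).
\end{equation}
\end{lemma}

\begin{proof}
Let $n(W)\le|W|$ be the number of rows which meet $W\subseteq\Lambda$. Since $n(W)e^{-2s|W|}\le1/s$, the operator $H\mapsto(D_IT_sH)_I$ has norm at most $s^{-1/2}$ from $L_2$ to $\ell_2(L_2)$. Its norm from $L_\infty$ to $\ell_\infty(L_\infty)$ is at most $2$. Interpolation gives the first estimate.

For the second, let $S_t$ resample each whole row with probability $1-e^{-t}$, so that $S_t\xi_W=e^{-tn(W)}\xi_W$. Fix $\xi$, let $\xi'$ be the resampled point, and let $\beta_I$ be the indicator that row $I$ was kept. Then
$$D_IS_tH(\xi)=(1-e^{-t})^{-1}\,\E\big[H(\xi')(\beta_I-e^{-t})\big].$$
Bessel's inequality gives $(\nabla S_tH)^2\le(e^t-1)^{-1}S_t(H^2)$, and so
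\begin{equation}\label{eq:bessel}
\norm{\nabla S_tH}_q\le t^{-1/2}\norm H_q .
\end{equation}
Let $m=\lceil q/2\rceil$ and $t\le s$. The operator $(1-S_t)^mT_s$ has norm at most $\sup_n(tn)^me^{-sn}\le m!(t/s)^m$ on $L_2$, and at most $2^m$ on $L_\infty$. Its norm on $L_q$ is therefore $\lesssim t/s$. Since $S_{2t}=S_t^2$, telescoping gives
$$
T_s=\big(1-(1-S_s)^m\big)T_s+\sum_{t=s/2,\,s/4,\ldots}\big((1+S_t)^m-1\big)(1-S_t)^mT_s .
$$
The polynomials $1-(1-z)^m$ and $(1+z)^m-1$ are divisible by $z$. So \eqref{eq:bessel} bounds $\norm{\nabla T_sH}_q$ by a multiple of $(s^{-1/2}+\sum_tt^{1/2}/s)\norm H_q$, as required.

For \eqref{eq:sampling}, order the rows. For fixed $B$, the martingale differences of $H-E_BH$ are $E_{\{I'\in B:I'>I\}}D_IH$, $I\in B$. By \eqref{eq:BR}, Jensen's inequality and \eqref{eq:doob},
$$\norm{H-E_BH}_q\lesssim\Norm{\Big(\sum_{I\in B}|D_IH|^2\Big)^{1/2}}_q .$$
Finally, \eqref{eq:BR} for the independent symmetric variables $\pm c_I\one_{\{I\in B\}}$ gives
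$$\E\Big(\sum_{I\in B}c_I^2\Big)^{q/2}\lesssim\Big(\vartheta\sum_Ic_I^2\Big)^{q/2}+\vartheta\sum_I|c_I|^q.$$
Apply this with $c_I=D_IH(\xi)$ and integrate.
\end{proof}

\section{The main theorem}

Let $2<p,q<\infty$, let $k\ge2$ be a power of two, and put $\vartheta=k^{-2+2/q}$. Take independent random signs $\xi_{j,K}$ for $1\le j\le k$ and $K\in\D$. For $a\in\N^k$ define
$$x_a(\xi)=\sum_{j=1}^k\ \sum_{K\in\D_{a_j}}\xi_{j,K}\one_K\in L_p .$$
Note that $|x_a(\xi)|\le k$. For $I\in\D$ put $\Lambda_I=\{(j,K):K\subseteq I\}$.

Given $l$, let $a_1,\ldots,a_k\ge l$ be finitely valued random integers, independent of each other and of the signs. We perturb the random point $x=x_a(\xi)$ in three ways.
\begin{itemize}
\item To obtain $x^j$, replace $\zeta_j=(a_j,(\xi_{j,K})_K)$ by an independent copy.
\item To obtain $x^\circ$, resample each sign independently with probability $1-e^{-1/k}$.
\item To obtain $x^B$, let $B$ contain each $I\in\D_l$ independently with probability $\vartheta$, and resample all signs in the rows $\Lambda_I$, $I\in B$.
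\end{itemize}
For a random element $F$ of $L_q$, we write $\norm F_{(q)}=(\E\norm F_q^q)^{1/q}$.

\begin{proposition}\label{prop:inequality}
Let $Y\subseteq L_q$ contain no copy of $L_q$, let $f:L_p\to Y$ be uniformly continuous on bounded sets, and let $\eps>0$. For every sufficiently large $l$, the laws of $a_1,\ldots,a_k$ can be chosen so that
$$\norm{f(x)-f(x^B)}_{(q)}\le C_q(\alpha+\eps),$$
where $\alpha=\norm{f(x)-f(x^\circ)}_{(q)}+\max_j\norm{f(x)-f(x^j)}_{(q)}$.
\end{proposition}

\begin{proof}
Put $r=q/2$, and let $u$ be the least element of $2^{\Z}$ with $u\ge k^{-1+2/q}$. Then $1/k\le u\le1$.

\medskip\noindent\textbf{The limiting influences.}
Expand $F_a=f\circ x_a=\sum_W\widehat F_a(W)\xi_W$, with $\widehat F_a(W)\in Y$. For $I\in\D_l$ and $\min a\ge l$ put
$$\nu_a(I)=\sum_W|W\cap\Lambda_I|\,e^{-2u|W|}\,\widehat F_a(W)^2\in L_r .$$
This is additive in $I$ where it is defined, and pointwise
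\begin{equation}\label{eq:influence}
\E_\xi|D_IT_uF_a|^2\le\nu_a(I)\le u^{-1}\E_\xi|D_IF_a|^2 .
\end{equation}
If $\omega$ is the modulus of continuity of $f$ on the ball of radius $k$, it follows that
$$\norm{\nu_a(I)}_r\le u^{-1}\omega(2k|I|^{1/p})^2.$$
Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$, and take the iterated weak limit
$$\nu(I)=\lim_{a_1,\mathcal U}\cdots\lim_{a_k,\mathcal U}\nu_a(I).$$
Then $\nu$ is additive and $\max_{I\in\D_l}\norm{\nu(I)}_r\to0$.

We claim that $\nu(I)\in\V(Y)$. Let $d(\xi,\xi')$ be the sum of $|K|$ over the pairs $(j,K)$ with $K\in\D_{a_j}$ and $\xi_{j,K}\ne\xi'_{j,K}$. Then $\norm{x_a(\xi)-x_a(\xi')}_p\le2k\,d(\xi,\xi')^{1/p}$. Given $y^*\in Y^*$ and $\delta>0$, there is thus $L$, independent of $a$, such that $\varphi=y^*\circ F_a$ satisfies $|\varphi(\xi)-\varphi(\xi')|\le\delta+Ld(\xi,\xi')$. The function $\min_{\xi'}(\varphi(\xi')+Ld(\cdot,\xi'))$ is within $\delta$ of $\varphi$ and is $L$-Lipschitz for $d$. By the Poincar\'e inequality on the cube, its variance is at most $L^2\sum_j2^{-a_j}$. Hence the variance of $y^*\circ F_a$ tends to zero as $\min a\to\infty$.

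If $P$ is a finite rank projection on $Y$, it follows that $\sum_{W\ne\emptyset}\norm{P\widehat F_a(W)}_q^2\to0$. The weights in $\nu_a(I)$ are at most $1/u$ and vanish at $W=\emptyset$. So replacing $\widehat F_a(W)$ by $(1-P)\widehat F_a(W)$ changes $\nu_a(I)^{1/2}$ by $o(1)$ in $L_q$. Thus the distance from $\nu_a(I)$ to $\mathcal S(\ker P)$ tends to zero. This distance is weakly lower semicontinuous, and the claim follows.

\medskip\noindent\textbf{The choice of levels.}
By Proposition~\ref{prop:linear}, for all large $l$ we have $C_{q,k}\sum_{I\in\D_l}\norm{\nu(I)}_r^r<\eps^q$, where $C_{q,k}$ is the constant of Lemma~\ref{lem:rare}. Fix such an $l$. By Mazur's lemma, the outer limit in the definition of $(\nu(I))_{I\in\D_l}$ can be replaced, with arbitrarily small error in norm, by a finite convex combination of terms with $a_1\ge l$. This combination commutes with the remaining limits. Repeating the step for $a_2,\ldots,a_k$, we obtain a product law for $a$ such that
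\begin{equation}\label{eq:levels}
C_{q,k}\sum_{I\in\D_l}\norm{\E_a\nu_a(I)}_r^r<\eps^q .
\end{equation}

\medskip\noindent\textbf{The estimate.}
Put $F=f(x)$ and $G=T_{1/k}F$. Only finitely many signs occur. We apply the scalar inequalities at each point of $[0,1]$, and at each value of $a$ when they concern only the signs, and then integrate their $q$th powers. Accordingly, $J$ is now computed with $\norm\cdot_{(q)}$.

We have $\norm{F-G}_{(q)}\le\alpha$ and $\norm{\partial_jF}_{(q)}\le\alpha$. The operators $\partial_j$, $D_I$ and $T_s$ commute. Lemma~\ref{lem:rare} for the functions $D_IT_uF$, together with \eqref{eq:influence}, \eqref{eq:levels} and \eqref{eq:smoothing}, gives
$$J(T_uF)^q\le2^q\sum_{j=1}^kJ(T_u\partial_jF)^q+\eps^q\lesssim\frac ku\,\alpha^q+\eps^q .$$
Let $s$ run over $2^{\Z}\cap[1/k,1)$. By \eqref{eq:markov}, $\norm{F-T_sF}_{(q)}\lesssim\sqrt{sk}\,\alpha$. Since $G=T_uF+\sum_{s<u}T_s(F-T_sF)$, the first estimate in \eqref{eq:smoothing} and the choice of $u$ yield
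\begin{equation}\label{eq:J}
J(G)\lesssim(k/u)^{1/q}\alpha+\eps+\sum_{s<u}s^{-1/q}\sqrt{sk}\,\alpha\lesssim\vartheta^{-1/q}\alpha+\eps .
\end{equation}
The martingale differences of $F$ with respect to $\zeta_1,\ldots,\zeta_k$ have norm at most $\alpha$. So \eqref{eq:BR} gives $\norm{F-\E F}_{(q)}\lesssim\sqrt k\,\alpha$. Since $G=\E F+T_1(F-\E F)+\sum_sT_s(F-T_sF)$, the second estimate in \eqref{eq:smoothing} yields
\begin{equation}\label{eq:grad}
\norm{\nabla G}_{(q)}\lesssim\sqrt k\,(\log k)\,\alpha\lesssim\vartheta^{-1/2}\alpha .
\end{equation}
Finally, by \eqref{eq:sampling}, \eqref{eq:J} and \eqref{eq:grad},
\[
\norm{f(x)-f(x^B)}_{(q)}\le2\norm{F-E_BF}_{(q)}\le4\alpha+2\norm{G-E_BG}_{(q)}\lesssim\alpha+\eps .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $2<p\le q<\infty$ with $p/4+1/q>1$. For a subspace $Y$ of $L_q$ the following are equivalent.
\begin{enumerate}
\item $L_p$ coarsely embeds into $Y$.
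\item $L_p$ uniformly embeds into $Y$.
\item $L_p$ quasisymmetrically embeds into $Y$.
\item $L_q$ is isomorphic to a subspace of $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
The metric space $(L_p,\norm{x-y}^{p/q})$ embeds isometrically into $L_q$ \cite[Remark~5.10]{MN04}. So (4) implies the other three conditions.

Suppose that (4) fails. We first measure the perturbations in $L_p$, conditionally on $(a,\xi)$. Clearly $\norm{x-x^j}_p\le2$. At each point, $|x-x^\circ|$ is at most twice a binomial variable of mean at most one. So for every $b<\infty$,
\begin{equation}\label{eq:short}
\E\big(\norm{x-x^\circ}_p^b\,\big|\,a,\xi\big)\le C_{p,b}.
\end{equation}
Identify $B$ with the union of its intervals. Then $x-x^B=(x-x')\one_B$, where $x'=x_a(\xi')$ and $\xi'$ is an independent copy of $\xi$. Take $l$ with $2^{-l}\le\vartheta$. For fixed $a$, the variable $Z=\norm{x'\one_B}_p^p$ satisfies $\E Z\ge\vartheta k^{p/2}$. Khintchine's inequality gives $\E Z^2\le C_p(\vartheta^2+\vartheta2^{-l})k^p$. We use the Paley--Zygmund inequality, the symmetry of $x'$, and the bound $\max_\pm\norm{(x\pm x')\one_B}_p\ge\norm{x'\one_B}_p$. They give $c=c(p)>0$ such that
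\begin{equation}\label{eq:long}
\PP\big(\norm{x-x^B}_p\ge ck^\gamma\,\big|\,a,\xi\big)\ge c,\qquad
\gamma=\frac12-\frac{2-2/q}p=\frac2p\Big(\frac p4+\frac1q-1\Big)>0 .
\end{equation}
Below, implicit constants are independent of $k$.

Let $f:L_p\to Y$ be a coarse embedding. By Lemma~\ref{lem:smooth} we may assume that it is uniformly continuous. Proposition~\ref{prop:inequality}, \eqref{eq:short} and \eqref{eq:long} give $\rho_f(ck^\gamma)\lesssim\omega_f(1)$. This fails for large $k$.

If $f$ is a uniform embedding, the same argument for $f(k^{-\gamma}\,\cdot)$ gives $\rho_f(c)\lesssim\omega_f(k^{-\gamma})$. This also fails for large $k$.

If $f$ is quasisymmetric, put $w(y)=\norm{f(y+\one)-f(y)}$. Then
$$\frac{w(y)}{\eta(1/\norm{y-z})}\le\norm{f(y)-f(z)}\le\eta(\norm{y-z})\,w(y).$$
In particular, $\norm{f(0)-f(\one)}\le2\eta(k+1)w(y)$ when $\norm y\le k$. So we may use $\eps=\inf_{\norm y\le k}w(y)>0$ in Proposition~\ref{prop:inequality}. As $\eta$ has polynomial growth, \eqref{eq:short} gives $\alpha+\eps\lesssim\norm{w(x)}_{(q)}$. By \eqref{eq:long}, $\norm{f(x)-f(x^B)}_{(q)}\gtrsim\norm{w(x)}_{(q)}/\eta(c^{-1}k^{-\gamma})$. Hence $\eta(c^{-1}k^{-\gamma})\gtrsim1$, which again fails for large $k$.
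\end{proof}

Since $p/4+1/p>1$ for $p>2$, the theorem applies to every subspace of $L_p$. Each copy of $L_p$ in $L_p$ contains a further copy which is complemented \cite[Theorem~9.1]{JMST}. Pe{\l}czy\'nski's decomposition method therefore gives the following.

\begin{corollary}\label{cor:complemented}
Let $2<p<\infty$. If $L_p$ embeds coarsely, uniformly or quasisymmetrically into a complemented subspace $Y$ of $L_p$, then $Y$ is isomorphic to $L_p$.
\end{corollary}

\begin{corollary}\label{cor:chain}
Let $2<p<\infty$. There are complemented subspaces $X_\alpha$, $\alpha<\omega_1$, of $L_p$ such that, for $\alpha<\beta$, the space $X_\alpha$ embeds linearly into $X_\beta$, while $X_\beta$ does not coarsely embed into $X_\alpha$.
\end{corollary}

\begin{proof}
We recall the index of Bourgain, Rosenthal and Schechtman \cite[Section~2]{BRS}. For $m\in\N$, consider the linear maps $U:\operatorname{span}\{\one_I:I\in\D_n\}\to X$, $n\ge0$, with $m^{-1}\norm h_p\le\norm{Uh}\le\norm h_p$, ordered by extension. These trees are all well founded exactly when $X$ contains no copy of $L_p$. The index of $X$ is the supremum of their ranks. The same paper constructs complemented subspaces $R_p^\alpha$, $\alpha<\omega_1$, of $L_p$. They increase under linear embeddability, contain no copy of $L_p$, and have indices unbounded in $\omega_1$.

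Fix $\alpha$, and let $\mathcal A$ be the set of subspaces of $L_p$ which coarsely embed into $R_p^\alpha$. It is analytic in the Effros Borel structure, because a coarse embedding need only be given on a dense sequence, and such a sequence can be selected in a Borel way. By Theorem~\ref{thm:main}, no member of $\mathcal A$ contains $L_p$. Thus proper extension of $U$, with $X$ and $m$ fixed, is a well founded analytic relation on the triples $(X,m,U)$ with $X\in\mathcal A$. It has countable rank \cite[Theorem~31.1]{Kechris}. Hence $R_p^\beta\notin\mathcal A$ for all sufficiently large $\beta$. Now choose the spaces $X_\alpha$ among the $R_p^\beta$ by transfinite recursion.
\end{proof}

\section{An embedding below the threshold}

\begin{theorem}\label{thm:flexible}
Let $2<p<\infty$ and $1\le q<\infty$, with $p/4+1/q<1$. Then $L_p$ coarsely embeds into a subspace of $L_q$ which contains no isomorphic copy of $L_q$.
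\end{theorem}

The hypothesis gives $q>p$ and $(p-2)q<2(q-2)$. Fix $\kappa>1$, $\beta<2$ and an integer $g\ge3$ with
\begin{equation}\label{eq:parameters}
\kappa^2(p-2)q<\beta(q-2),\qquad\kappa^{g-2}\ge2p .
\end{equation}
Put $m_{j+1}=m_j^\kappa$ and $M_j=m_j^\beta$, where $m_1\ge4$ is so large that $m_2\ge4m_1$. Constants in this section may depend on all these choices. We embed the space $X$ of mean zero functions in $L_p$, which is isomorphic to $L_p$.

\subsection{Blocks and random cuts}
Let $E_n$ be the conditional expectation with respect to $\D_n$. For $x\in X$ and $n\ge1$ put
$$d_n(x)=E_nx-E_{n-1}x,\qquad t_n(x)=\Norm{\Big(\sum_{i\ge n}d_i(x)^2\Big)^{1/2}}_p,$$
and let $t_0(x)=\infty$. For $n\ge1$ the $t_n$ are seminorms decreasing to zero, and $t_1$ is equivalent to the norm.

Let $\psi_j$ equal $1$ at $m_{j+1}$, vanish outside $(m_j,m_{j+2})$, and be affine in $\log t$ on the two intervals in between. Define the blocks
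$$x^{(j)}=\sum_{n\ge1}\psi_j(t_n(x))\,d_n(x).$$
Only finitely many are nonzero. By \eqref{eq:BR},
\begin{equation}\label{eq:blocks}
\norm{x^{(j)}}_p\lesssim m_{j+2},\qquad\Norm{x-\sum_jx^{(j)}}_p\lesssim1 .
\end{equation}
Fix a Lipschitz function $\varrho\ge0$ supported in $[2^{-p},1]$, with $\int\varrho^2=1$. Define finitely supported probability measures on $\{0,1,2,\ldots\}$ by
$$\pi_j^x(n)=\int_{(t_{n+1}(x)/m_j)^p}^{(t_n(x)/m_j)^p}\varrho^2 .$$
If $\pi_j^x(n)>0$, then $t_{n+1}(x)<m_j<2t_n(x)$. So, whenever $\pi_j^x(N_j)>0$ for all $j$, the sequence $(N_j)$ is nonincreasing and eventually zero, and
\begin{equation}\label{eq:support}
E_{N_j}x^{(j)}=x^{(j)},\qquad E_{N_{j+g}}x^{(j)}=0 .
\end{equation}

\begin{lemma}\label{lem:cuts}
If $\delta=t_1(x-y)\le1$, then
$$
\Norm{\Big(\sum_j|x^{(j)}-y^{(j)}|^2\Big)^{1/2}}_p\lesssim\delta,\qquad
\Norm{\sqrt{\pi_j^x}-\sqrt{\pi_j^y}}_2\lesssim\frac\delta{m_j}.
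$$
\end{lemma}

\begin{proof}
Write
$$
x^{(j)}-y^{(j)}=\sum_n\psi_j(t_n(x))d_n(x-y)+\sum_n\big(\psi_j(t_n(x))-\psi_j(t_n(y))\big)d_n(y).
$$
The first sums satisfy the required square function bound by \eqref{eq:BR} and Khintchine's inequality, since $\sum_j\psi_j\le1$. In the second sum, the coefficients are $\lesssim\delta/(t_n(y)\log m_j)$. Group the indices $n$ according to the interval $(2^{i-1},2^i]$ containing $t_n(y)$. Only $O(\log m_j)$ groups contribute, and each has square function of norm $\lesssim\delta/\log m_j$. As $p\ge2$, the second sum has norm $\lesssim\delta(\log m_j)^{-1/2}$. This is summable in $j$, which proves the first estimate.

For the second, let $c\in\ell_2$, and put $s_n=(\sum_{i\ge n}c_i^2)^{1/2}$ and $W_n(c)=(s_n^p-s_{n+1}^p)^{1/2}$. For each $b>0$ we have $s_n^b-s_{n+1}^b\approx_bc_n^2s_n^{b-2}$. Regard $W_n$ as a function of $|c_n|$ and $s_{n+1}$. Its partial derivatives are then $\lesssim s_n^{p/2-1}$ and $\lesssim|c_n|s_n^{p/2-2}$, respectively. Moreover, $\sum_nc_n^2s_n^{p-4}\lesssim s_1^{p-2}$ by telescoping. Integration along a segment gives
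$$\norm{W(c)-W(c')}_2\lesssim(\norm c_2+\norm{c'}_2)^{p/2-1}\norm{c-c'}_2 .$$
Put $m=m_j$ and $w_n=(t_n^p-t_{n+1}^p)^{1/2}$. Let $n_0\ge1$ be least with $t_{n_0}(x)\le2m$, so that $t_{n_0}(y)\le3m$. Apply the last inequality pointwise to $(d_n(x))_{n\ge n_0}$ and $(d_n(y))_{n\ge n_0}$. The triangle inequality in $L_2$ and H\"older's inequality give
$$\sum_{n\ge n_0}|w_n(x)-w_n(y)|^2\lesssim m^{p-2}\delta^2 .$$
For $n\ge n_0$ we have $\sqrt{\pi_j^x(n)}=m^{-p/2}w_n(x)b_n(x)$, where
$$b_n^2=\int_0^1\varrho\big(m^{-p}((1-s)t_{n+1}^p+st_n^p)\big)^2\,ds .$$
Here $b_n\lesssim1$ and $|b_n(x)-b_n(y)|\lesssim\delta/m$. Since $\sum_{n\ge n_0}w_n(x)^2\le(2m)^p$, these indices contribute $O(\delta/m)$. For $n<n_0$, both $t_n(x)$ and $t_n(y)$ exceed $m$. So both measures vanish at $n<n_0-1$. At $n=n_0-1$ their square roots are given by $\norm{\varrho((t_{n_0}/m)^p+\cdot)}_{L_2(0,1)}$, and so differ by $O(\delta/m)$.
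\end{proof}

\subsection{Two nonlinear maps}
For nonnegative $a,b\in\ell_q$ put
$$
Q(a,b)=\sum_i(a_i+b_i)^{q-2}(a_i-b_i)^2,\qquad Z(a,b)=\sum_{i:\,b_i=0}a_i^q .
$$
Define $\Phi:\R\to\ell_q$ by
$$\Phi(s)=\big(\lambda^{p/q}(1-|s/\lambda-i|)_+\big)_{\lambda\in2^{\Z},\ i\in\Z\setminus\{0\}} .$$
Then $\Phi(0)=0$. For $a=\Phi(s)$ and $b=\Phi(s')$,
\begin{equation}\label{eq:tent}
\norm{a-b}_q^q\approx Z(a,b)+Z(b,a)\approx|s-s'|^p,\qquad Q(a,b)\lesssim(|s|+|s'|)^{p-2}|s-s'|^2 .
\end{equation}
Indeed, at most four coordinates contribute for each $\lambda$. Their sizes are at most $\lambda^{p/q}\min\{1,(|s|+|s'|)/\lambda\}$, and their differences are at most $\lambda^{p/q}\min\{1,|s-s'|/\lambda\}$. Summing over $\lambda$ gives the upper bounds, since $2<p<q$. For the lower bounds, assume $|s|\ge|s'|$. Take $|s-s'|/8<\lambda\le|s-s'|/4$ and an integer $i$ nearest to $s/\lambda$. Then $i\ne0$, and at this coordinate $a\ge\lambda^{p/q}/2$ and $b=0$.

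The second map takes $a\ge0$ to the $q$th root of the law of independent Poisson variables with means $a_i^q$. With $\mathbf n$ ranging over the finitely supported multi-indices, put
$$\mathcal P(a)=\big(e^{-\norm a_q^q/q}\,a^{\mathbf n}/(\mathbf n!)^{1/q}\big)_{\mathbf n}.$$
This is a unit vector in $\ell_q$.

\begin{lemma}\label{lem:poisson}
For nonnegative $a,b\in\ell_q$ and scalars $s,t\ge0$,
$$
\norm{\mathcal P(a)-\mathcal P(b)}_q^q\lesssim\norm{a-b}_q^q+Q(a,b)^{q/2},\qquad
\norm{s\mathcal P(a)-t\mathcal P(b)}_q^q\ge s^q\big(1-e^{-Z(a,b)}\big).
$$
\end{lemma}

\begin{proof}
For the first estimate we may assume, by Fatou's lemma, that $a$ and $b$ have the same finite support. Put $v=b-a$. At a point $c$ of the segment, the derivative of $\mathcal P$ in the direction $v$ has coordinates $\mathcal P(c)_{\mathbf n}\sum_i(n_i-c_i^q)v_i/c_i$. The $q$th power of its norm is $\E|\sum_i(n_i-c_i^q)v_i/c_i|^q$, where the $n_i$ are independent Poisson variables with means $c_i^q$. A Poisson variable of mean $\lambda$ has centered $q$th moment $\lesssim\lambda+\lambda^{q/2}$. So \eqref{eq:BR} bounds this quantity by a multiple of $\norm v_q^q+(\sum c_i^{q-2}v_i^2)^{q/2}$. Now integrate along the segment.

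For the second estimate, sum only over those $\mathbf n$ which involve some $i$ with $b_i=0$.
\end{proof}

\subsection{The map at one scale}
For $v\in X$ put $\Phi_N(v)=(|I|^{1/q}\Phi((E_Nv)|_I))_{I\in\D_N}\in\ell_q$. Define
$$U_j(x)=\Big(\big(M_j\pi_j^x(N)\big)^{1/q}\,\mathcal P\big(M_j^{-1/q}\Phi_N(x^{(j)})\big)\Big)_{N\ge0}\in\ell_q .$$
For each $x$ we have $U_j(x)=U_j(0)$ for all large $j$. These maps will detect the last term in \eqref{eq:BR}.

To detect the conditional variance, take the following independent variables on a probability space $\Omega$: standard exponential variables $e_{i,N}$, called \emph{clocks}; uniform strings $\sigma_{i,N}\in\{0,1\}^N$; and signs $r_{j,n}$. Let $N_i(x)$ be the $N$ which minimizes $e_{i,N}/\pi_i^x(N)$. It has law $\pi_i^x$. Two probability measures $\pi,\pi'$ select the same point $N$ of their common support with probability
$$\Big(\sum_n\max\Big\{\frac{\pi(n)}{\pi(N)},\frac{\pi'(n)}{\pi'(N)}\Big\}\Big)^{-1}\ge\frac{\min\{\pi(N),\pi'(N)\}}{\sum_n\max\{\pi(n),\pi'(n)\}}.$$
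Summing over $N$ gives
\begin{equation}\label{eq:coupling}
\PP\big(N_i(x)\ne N_i(y)\big)\le\norm{\pi_i^x-\pi_i^y}_1 .
\end{equation}

Write $N_i=N_i(x)$, and define random intervals $A_i=A_i(x)\in\D_{N_i}$ by downward recursion. If $N_i=0$, then $A_i=[0,1)$. Otherwise $A_i$ is the subinterval of $A_{i+1}$ whose binary digits in places $N_{i+1}+1,\ldots,N_i$ are those of $\sigma_{i,N_i}$. Given the clocks, $(A_i)$ is distributed as the sequence of intervals of generations $(N_i)$ around one uniform point. Let $R_j$ be a linear isometry of $L_2$ onto the closed span of $(r_{j,n})_n$ in $L_2(\Omega)$. For a finitely supported sequence $v=(v_j)$ in $L_p$ put
$$L_x(v)=\sum_jR_j\big(|A_{j+g}|^{-1/2}\one_{A_{j+g}}v_j\big).$$
By Khintchine's inequality and \eqref{eq:doob},
\begin{equation}\label{eq:conditional}
\E\big(|L_x(v)|^p\,\big|\,\text{clocks}\big)\approx\Norm{\Big(\sum_jE_{N_{j+g}}v_j^2\Big)^{1/2}}_p^p\lesssim\Norm{\Big(\sum_jv_j^2\Big)^{1/2}}_p^p .
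\end{equation}
Put $L(x)=L_x((x^{(j)})_j)$, and define
$$h(x)=\big((U_j(x)-U_j(0))_j,\ \Phi(L(x))\big)\in\ell_q\oplus_qL_q(\Omega;\ell_q).$$

\begin{proposition}\label{prop:onescale}
We have $h(0)=0$, and $\norm{h(x)-h(y)}^q\lesssim\delta$ whenever $\delta=t_1(x-y)\le1$. There are $c,R>0$ such that $\norm{h(x)-h(y)}\ge c$ whenever $\norm{x-y}_p\ge R$.
\end{proposition}

\begin{proof}
Put $z_j=x^{(j)}-y^{(j)}$, and first let $\delta\le1$. In $U_j$, change first the weights and then the unit vectors. For the weights use $|s^{1/q}-t^{1/q}|^q\le|\sqrt s-\sqrt t|^2$ and Lemma~\ref{lem:cuts}. For the unit vectors use Lemma~\ref{lem:poisson}, \eqref{eq:tent}, H\"older's inequality and \eqref{eq:blocks}. We obtain
$$
\norm{U_j(x)-U_j(y)}^q\lesssim\frac{M_j\delta^2}{m_j^2}+\norm{z_j}_p^p+M_j^{1-q/2}\big(m_{j+2}^{p-2}\delta^2\big)^{q/2}.
$$
The first terms are summable because $\beta<2$, and the third by \eqref{eq:parameters}. Lemma~\ref{lem:cuts} gives $\sum_j\norm{z_j}_p^p\lesssim\delta^p$.

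Next fix the clocks. If $N_i(x)=N_i(y)$ for all $i$, then $L(x)-L(y)=L_x((z_j))$. Otherwise let $i$ be the largest index of disagreement. Then $A_{j+g}(x)=A_{j+g}(y)$ for $j>i-g$. By \eqref{eq:conditional} and Lemma~\ref{lem:cuts}, the terms with equal intervals contribute $O(\delta)$ to the conditional $L_p$ norm of $L(x)-L(y)$. Other terms occur only if $i>g$, and by \eqref{eq:blocks} they contribute $O(m_{i-g+2})$. The index $i$ occurs with probability $O(\delta/m_i)$, by \eqref{eq:coupling} and Lemma~\ref{lem:cuts}. Thus \eqref{eq:tent} and \eqref{eq:parameters} give
$$
\norm{\Phi(L(x))-\Phi(L(y))}^q\approx\E|L(x)-L(y)|^p\lesssim\delta^p+\delta\sum_{i>g}\frac{m_{i-g+2}^p}{m_i}\lesssim\delta .
$$

Now let $x,y$ be arbitrary, with $\norm{h(x)-h(y)}<c$ for a small constant $c$. Taking the norms of the components of $U_j$ gives
$$\norm{\pi_j^x-\pi_j^y}_1\le2q\norm{(\pi_j^x)^{1/q}-(\pi_j^y)^{1/q}}_q\le2qcM_j^{-1/q}.$$
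So we may assume $\sum_j\norm{\pi_j^x-\pi_j^y}_1\le1/2$. In particular, $\sum_N\min\{\pi_j^x(N),\pi_j^y(N)\}\ge1/2$. For $N$ in both supports, $E_N$ fixes $x^{(j)}$ and $y^{(j)}$. The lower bounds in Lemma~\ref{lem:poisson} and \eqref{eq:tent} now yield
$$\norm{U_j(x)-U_j(y)}^q\gtrsim\min\{M_j,\norm{z_j}_p^p\}.$$
For small $c$ it follows that $\sum_j\norm{z_j}_p^p\le1$.

By \eqref{eq:coupling}, all the cuts of $x$ and $y$ agree with probability at least $1/2$. Since $\E|L(x)-L(y)|^p\lesssim1$, \eqref{eq:conditional} provides a common sequence of cuts $(N_j)$ with
$$\Norm{\Big(\sum_jE_{N_{j+g}}z_j^2\Big)^{1/2}}_p\lesssim1.$$
By \eqref{eq:support}, the $z_j$ in each residue class modulo $g$, taken in decreasing order of $j$, are martingale differences for the expectations $E_{N_j}$. Hence \eqref{eq:BR} gives $\norm{\sum_jz_j}_p\lesssim1$, and \eqref{eq:blocks} gives $\norm{x-y}_p\lesssim1$.
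\end{proof}

\subsection{The target space}
Call a Banach space \emph{small} if it is isomorphic to a subspace of $\ell_q(\ell_2)$. No bound on the isomorphism constant is required.

\begin{lemma}\label{lem:small}
Let $K\subseteq X$ be bounded and $\eps>0$. Then $h(K)$ lies within distance $\eps$ of a small subspace of $\ell_q\oplus_qL_q(\Omega;\ell_q)$.
\end{lemma}

\begin{proof}
We use two facts about a countable product of countable probability spaces. Let $F=\sum_SF_S$ be the Hoeffding decomposition, and put $\Pi_dF=\sum_{|S|=d}F_S$. First, $\norm{\Pi_d}_{L_q\to L_q}\le C_q^d$ \cite{Bourgain,Kwapien}. Second, decoupling \cite[Chapter~3]{dlPG} and the Rosenthal inequality for canonical $U$-statistics \cite[Section~2]{GLZ} give
$$
\norm{\Pi_dF}_q^q\approx_{q,d}\sum_{|V|\le d}\E\Big(\sum_{S\supseteq V,\ |S|=d}\E^{S\setminus V}F_S^2\Big)^{q/2},
$$
where $\E^{S\setminus V}$ integrates the coordinates in $S\setminus V$. Each outer expectation is a countable sum of $q$th powers of Hilbertian seminorms. So the range of $\Pi_d$ is small.

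For large $s$, the operator $T_s=\sum_de^{-sd}\Pi_d$ lies in the norm closed span of the $\Pi_d$. The map $s\mapsto T_s$ is real analytic on $(0,\infty)$ for the operator norm on $L_q$ \cite[Chapter~III]{Stein}. Hence $T_s$ lies in that span for every $s>0$. Letting it act coordinatewise, we see that $T_s$ maps each bounded set of $\ell_q$-valued $L_q$ functions arbitrarily close to a small subspace.

It remains to approximate $\Phi(L(x))$, $x\in K$, by such images. Constants may now depend on $K$. Only finitely many $j$ have $x^{(j)}\ne0$ or $\pi_j^x(0)\ne1$ for some $x\in K$. Round each clock up to a power of $1+\tau$, break ties by the smallest index, and let $L'(x)$ be the resulting version of $L(x)$. A cut can change only if the second smallest ratio $e_{i,N}/\pi_i^x(N)$ is within a factor $1+\tau$ of the smallest. By lack of memory, this has probability at most $\tau$. The estimate \eqref{eq:conditional} also holds for the rounded clocks, so $\E|L(x)-L'(x)|^p\lesssim\tau$.

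The function $L'(x)$ depends on independent countably valued coordinates, namely the pairs consisting of a rounded clock and its string, and the signs $r_{j,n}$. Resample each with probability $1-e^{-s}$. For a given $i$, the probability that the old or the new minimizing pair is among the resampled ones is at most $2s$. If this happens for no relevant $i$, all the intervals $A_i$ are unchanged. Resampling the signs changes a Rademacher sum with coefficient vector $b$ by a variable with $p$th moment $\lesssim s\norm b_2^p$. Conditioning on the old and new clocks and on the set of resampled pairs, and using \eqref{eq:conditional}, we find that the change in $L'(x)$ has $p$th moment $\lesssim s$. By \eqref{eq:tent},
$$\norm{\Phi(L(x))-T_s\Phi(L'(x))}^q\lesssim\tau+s\qquad(x\in K).$$
Take $\tau$ and $s$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
Put $H(x)=(h(2^{-n}x))_{n\ge1}$, with the $\ell_q$-sum norm. By Proposition~\ref{prop:onescale}, $H$ is well defined, $\omega_H$ is finite, and
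$$\norm{H(x)-H(y)}^q\ge c^q\,\#\{n\ge1:2^{-n}\norm{x-y}_p\ge R\}.$$
So $H$ is a coarse embedding into a separable $L_q$-space. The tails of the series defining $\norm{H(x)}^q$ tend to zero uniformly on bounded sets. By Lemma~\ref{lem:small}, there are small subspaces $Y_i$ and maps $H_i:2^{i+1}B_X\to Y_i$, $i\ge0$, with $\norm{H_i(x)-H(x)}\le1$.

Let $(\chi_i)_{i\ge0}$ be the piecewise affine partition of unity on $[0,\infty)$ with nodes $2^i$, so that $\chi_i(2^i)=1$ and $\chi_0=1$ on $[0,1]$. Put $\widetilde H(x)=(\chi_i(\norm x)H(x))_i$. Since $\chi_i$ is $2^{1-i}$-Lipschitz and $\norm{H(x)}\lesssim1+\norm x$, the modulus $\omega_{\widetilde H}$ is finite. The vector $\widetilde H(x)-\widetilde H(y)$ has at most four nonzero coordinates, and their sum is $H(x)-H(y)$. So $\widetilde H$ is a coarse embedding. The map $x\mapsto(\chi_i(\norm x)H_i(x))_i$ is within distance one of $\widetilde H$. It is therefore a coarse embedding into
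$$Y=\Big(\bigoplus_{i\ge0}Y_i\Big)_{\ell_q},$$
which is isometric to a subspace of $L_q$.

Suppose that $Y$ contains $L_q$. Then it contains a complemented copy \cite[Theorem~9.1]{JMST}. By \cite[Theorem~1.1]{BRS}, if a space with an unconditional decomposition contains a complemented copy of $L_q$, then either one summand contains $L_q$ or some block sequence is equivalent to the Haar basis of $L_q$. The first alternative is impossible because $L_q$ does not embed linearly into $\ell_q(\ell_2)$ \cite{LP}. The second is impossible because block sequences of $(Y_i)$ span $\ell_q$.
\end{proof}

\section{Further Remarks}

\begin{remark}
The two proofs reach the threshold through the same computation. At distance $m$ from the origin, a unit perturbation changes the distribution of a cut by about $m^{-2}$ in squared Hellinger distance. So a vector whose position depends on the cut can have $q$th power norm $M\lesssim m^2$. The estimate for $U_j$ requires $M^{q-2}\gtrsim m^{(p-2)q}$. These demands are compatible, with room to spare, exactly when $p/4+1/q<1$. In Proposition~\ref{prop:inequality}, where $k=m^2$, the same two constraints are balanced by the choice of $u$.
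\end{remark}

\begin{remark}
Two questions remain. We do not know whether Theorem~\ref{thm:main} holds when $p/4+1/q=1$, for instance for $p=3$ and $q=4$. Also, Theorem~\ref{thm:flexible} concerns coarse embeddings only, and we have not shown that the threshold is sharp for uniform or quasisymmetric embeddings.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} F. Albiac and F. Baudier, \emph{Embeddability of snowflaked metrics with applications to the nonlinear geometry of the spaces $L_p$ and $\ell_p$ for $0<p<\infty$}, J. Geom. Anal. 25 (2015).

\bibitem{AS} O. Angel and Y. Spinka, \emph{Pairwise optimal coupling of multiple random variables}, arXiv:1903.00632.

\bibitem{Baudier} F. Baudier, \emph{Quantitative nonlinear embeddings into Lebesgue sequence spaces}, J. Topol. Anal. 8 (2016).

\bibitem{BL} F. Baudier and G. Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

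\bibitem{Bourgain} J. Bourgain, \emph{Walsh subspaces of $L^p$-product spaces}, S\'eminaire d'Analyse Fonctionnelle 1979--1980, \'Ecole Polytechnique.

\bibitem{BRS} J. Bourgain, H. P. Rosenthal and G. Schechtman, \emph{An ordinal $L^p$-index for Banach spaces, with application to complemented subspaces of $L^p$}, Ann. of Math. 114 (1981).

\bibitem{Burkholder} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. 1 (1973).

\bibitem{dlPG} V. H. de la Pe\~na and E. Gin\'e, \emph{Decoupling: From Dependence to Independence}, Springer, 1999.

\bibitem{GLZ} E. Gin\'e, R. Lata{\l}a and J. Zinn, \emph{Exponential and moment inequalities for $U$-statistics}, High Dimensional Probability II, Birkh\"auser, 2000.

\bibitem{HOS} R. Haydon, E. Odell and Th. Schlumprecht, \emph{Small subspaces of $L_p$}, Ann. of Math. 173 (2011).

\bibitem{Heinonen} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.

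\bibitem{JMST} W. B. Johnson, B. Maurey, G. Schechtman and L. Tzafriri, \emph{Symmetric structures in Banach spaces}, Mem. Amer. Math. Soc. 217 (1979).

\bibitem{KP} M. I. Kadec and A. Pe{\l}czy\'nski, \emph{Bases, lacunary sequences and complemented subspaces in the spaces $L_p$}, Studia Math. 21 (1962).

\bibitem{Kalton} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004).

\bibitem{KR} N. J. Kalton and N. L. Randrianarivony, \emph{The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$}, Math. Ann. 341 (2008).

\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Kwapien} S. Kwapie\'n, \emph{On Hoeffding decomposition in $L_p$}, Illinois J. Math. 54 (2010).

\bibitem{LP} J. Lindenstrauss and A. Pe{\l}czy\'nski, \emph{Contributions to the theory of the classical Banach spaces}, J. Funct. Anal. 8 (1971).

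\bibitem{MN04} M. Mendel and A. Naor, \emph{Euclidean quotients of finite metric spaces}, Adv. Math. 189 (2004).

\bibitem{MN08} M. Mendel and A. Naor, \emph{Metric cotype}, Ann. of Math. 168 (2008).

\bibitem{NaorQS} A. Naor, \emph{An application of metric cotype to quasisymmetric embeddings}, Metric and Differential Geometry, Progr. Math. 297, Birkh\"auser, 2012.

\bibitem{NaorRiesz} A. Naor, \emph{Discrete Riesz transforms and sharp metric $X_p$ inequalities}, Ann. of Math. 184 (2016).

\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. 134 (2006).

\bibitem{NSxp} A. Naor and G. Schechtman, \emph{Metric $X_p$ inequalities}, Forum Math. Pi 4 (2016).

\bibitem{NSpyth} A. Naor and G. Schechtman, \emph{Pythagorean powers of hypercubes}, Ann. Inst. Fourier 66 (2016).

\bibitem{Nowak} P. W. Nowak, \emph{On coarse embeddability into $\ell_p$-spaces and a conjecture of Dranishnikov}, Fund. Math. 189 (2006).

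\bibitem{Sari} B. Sar\i, \emph{A coarse-Lipschitz embedding of $c_0$ into a separable dual Banach space}, arXiv:2608.04117.

\bibitem{Stein} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

\bibitem{Sw} K. \'Swi\k{e}cicki, \emph{There is no equivariant coarse embedding of $L_p$ into $\ell_p$}, arXiv:2012.00097.

\end{thebibliography}

\end{document}
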